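\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
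\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}

\begin{document}

\title[Twisting along Levi subgroups]{Twisting along Levi subgroups, and nonamenable quantum groups with injective von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct nonamenable discrete quantum groups whose von Neumann algebras are injective. Thus Ruan's characterization of amenability for discrete Kac algebras does not extend to discrete quantum groups. The examples are dual to twists $G_q^\varphi$ of the $q$-deformation of a compact simple Lie group $G$, where $\varphi$ is a unitary fiber functor for the Levi subgroup attached to one simple root. If the longest element of the Weyl group does not send this root to its negative, then $L^\infty(G_q^\varphi)$ is injective for every $\varphi$, while for $q+q^{-1}\ge3$ the functor can be chosen so that $G_q^\varphi$ is not coamenable. For $G=\SU(3)$ we obtain discrete quantum groups that have injective von Neumann algebras and fail even the Haagerup property.
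\end{abstract}

\maketitle

\section*{Introduction}

A discrete group is amenable if and only if its von Neumann algebra is injective. It is a long-standing question whether the same is true for discrete quantum groups, see e.g.~\cite{BMT03,Tom06,SV14,Bra17}. Let $\G$ be a compact quantum group. By a theorem of Tomatsu~\cite{Tom06}, its discrete dual $\hat\G$ is amenable exactly when $\G$ is coamenable, and in this case $C_r(\G)$ is nuclear and $L^\infty(\G)$ is injective~\cite{BMT03,DLRZ02}. Ruan~\cite{Rua96} proved that, conversely, injectivity of $L^\infty(\G)$ implies amenability of $\hat\G$ when the Haar state is a trace. The converses that we know of for general $\G$ replace traciality by another hypothesis. So\l tan and Viselter~\cite{SV14} ask for a conditional expectation onto $L^\infty(\G)$ that maps $\ell^\infty(\hat\G)$ into the center, while Ng and Viselter~\cite{NV17} and Crann~\cite{Cra19} ask for a state that is invariant under the adjoint action. The Haagerup property is in a similar position. It passes from $\hat\G$ to $L^\infty(\G)$, and the opposite implication is known in the tracial case~\cite{DFSW16,CS15}. As far as we know, both questions have remained open in general. In this paper we answer both in the negative.

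Our method comes from the work of Neshveyev and Yamashita~\cite{NY15} on twists of the $q$-deformation $G_q$ of a compact Lie group $G$. To construct a fiber functor they work on a subgroup of $G_q$, namely the maximal torus $T$, on whose dual the relevant $3$-cocycle becomes a coboundary. They then realize the function algebra of the new quantum group as a fixed point algebra built from $C(G_q)$, and analyze it using Soibelman's representations. A twist supported on $T$ does not change the dimensions of representations, so it preserves coamenability. We enlarge $T$ by one simple root $\alpha_i$ and work on the resulting Levi subgroup $L=\SU_q(2)\cdot T$. The cocycle trick of~\cite{NY15} gives a tensor functor $\Rep(L)\to\Rep(\SU_{-q}(2))$, and the latter category has the fiber functors of Bichon, De Rijdt and Vaes~\cite{BDV06}, which increase dimensions. In this way we get fiber functors $\varphi$ on $\Rep(G_q)$ for which the corresponding quantum groups $G_q^\varphi$ are not coamenable.

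Inducing fiber functors from subgroups is a standard construction, see e.g.~\cite{DC11}, and for $G=\SU(n)$ it should be compared with the gluing of Hecke symmetries due to Gurevich~\cite{Gur91}. The new point is its effect on the von Neumann algebra. Passing from $G_q$ to $G_q^\varphi$ means twisting the function algebra twice, along the left and along the right translation action of~$L$. If both twists act on the same copy of $L^\infty(L)$, the result is essentially the algebra of a free orthogonal quantum group, which in the tracial case is not injective. If only one of them acts, the result is a linking algebra, which is always injective. Now suppose that the longest element $w_0$ of the Weyl group does not send $\alpha_i$ to $-\alpha_i$. Then $w_0$ has a reduced expression that both begins and ends with $s_i$, and the two actions of $L$ take place on different tensor factors. This leads to an isomorphism
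$$
L^\infty(G_q^\varphi)\cong\big(B'\vt B(\ell^2)\vt B\big)^T,
$$
where $B$ and $B'$ are linking algebras for $L$ (Theorem~\ref{thm:fixed}). It follows that $L^\infty(G_q^\varphi)$ is injective for every $\varphi$.

For $G=\SU(3)$ the isomorphism is explicit enough to produce relations between the generators, and from these we derive an inequality resembling relative property~(T). A helpful classical analogue is the nondiscrete group $\R^2\rtimes\SL(2,\Z)$. Its von Neumann algebra is injective, since $\SL(2,\Z)$ acts amenably on $\R^2\setminus\{0\}$, but the group does not have the Haagerup property. Our examples show that outside the Kac class a discrete quantum group can behave in the same way.

Altogether, for every simply connected compact simple Lie group $G$ with $w_0\ne-1$ and every $0<q<1$ with $q+q^{-1}\ge3$, we get a compact quantum group that is monoidally equivalent to $G_q$, is not coamenable, and has an injective von Neumann algebra (Theorem~\ref{thm:main}). For $G=\SU(3)$ and integer $q+q^{-1}\ge3$ it can be chosen so that its dual does not have the Haagerup property (Theorem~\ref{thm:haagerup}). The smallest example is defined by a $4\times4$ unitary matrix. We do not settle the C$^*$-algebraic variant of the problem, which asks whether nuclearity of $C_r(\G)$ implies coamenability. In fact, the examples of Theorem~\ref{thm:haagerup} have nonnuclear reduced C$^*$-algebras.

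\bigskip

\section{Preliminaries}

\subsection{Compact quantum groups}

We follow the conventions of~\cite{NT13}. For a compact quantum group $\G$ we write $\C[\G]$ for the Hopf $*$-algebra of matrix coefficients, $\varepsilon$ for its counit and $h$ for the Haar state. The C$^*$-algebra and the von Neumann algebra generated by $\C[\G]$ in the GNS-representation of $h$ are denoted by $C_r(\G)$ and $L^\infty(\G)$. The state $h$ is faithful on all three algebras. We say that $\G$ is \emph{coamenable} if $\varepsilon$ extends to a character of $C_r(\G)$. This is equivalent to amenability of $\hat\G$~\cite{Tom06}.

The objects of $\Rep(\G)$ are the finite dimensional unitary representations $U\in B(H_U)\otimes\C[\G]$, with tensor product $U\otimes V=U_{13}V_{23}$. We fix a set $\Irr(\G)$ of representatives of the irreducible ones. If $\pi$ is a linear map defined on $\C[\G]$, we abbreviate $(\iota\otimes\pi)(U)$ to $\pi(U)$.

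For irreducible $U$ there is a unique positive invertible $\rho_U\in B(H_U)$ such that $\Tr\rho_U=\Tr\rho_U^{-1}$ and such that, in an orthonormal basis of eigenvectors with eigenvalues $\rho_k$, the matrix $\big((\rho_k/\rho_l)^{1/2}u_{kl}^*\big)_{k,l}$ is unitary. The quantum dimension $\dim_qU=\Tr\rho_U$ depends only on the C$^*$-tensor category $\Rep(\G)$. We have $\rho_U=1$ if and only if $\dim_qU=\dim H_U$. If this holds for all $U$, then $\G$ is said to be of \emph{Kac type}. Ruan's theorem~\cite{Rua96} states that if $\G$ is of Kac type and $L^\infty(\G)$ is injective, then $\G$ is coamenable.

The discrete quantum group $\hat\G$ has the \emph{Haagerup property}~\cite{DFSW16} if $\varepsilon$ is a pointwise limit of states $\mu$ on $\C[\G]$ for which the function $U\mapsto\|\mu(U)\|$ on $\Irr(\G)$ vanishes at infinity.

\subsection{Fiber functors and linking algebras}
\label{sec:linking}

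Denote the forgetful functor $U\mapsto H_U$ by $\omega$. By Tannaka--Krein duality, any unitary fiber functor $\varphi$ on $\Rep(\G)$ defines a compact quantum group $\G^\varphi$ with the same representation category. The unitaries $\varphi(U)\otimes\varphi(V)\to\varphi(U\otimes V)$ will be suppressed in the notation. We need the following facts from \cite[Section~3]{BDV06}, see also \cite[Section~2.3]{NT13}.

For unitary fiber functors $\varphi$ and $\psi$, let $\BB(\varphi,\psi)$ be the universal unital $*$-algebra generated by the coefficients of unitaries
$$
X(U)=X_{\varphi\psi}(U)\in B(\psi(U),\varphi(U))\otimes\BB(\varphi,\psi),\qquad U\in\Rep(\G),
$$
such that $X(\mathbf 1)=1$ and
\begin{equation}\label{eq:link}
(\varphi(r)\otimes1)X(U)=X(V)(\psi(r)\otimes1),\qquad X(U\otimes V)=X(U)_{13}X(V)_{23}
\end{equation}
for all $U$, $V$ and all morphisms $r\colon U\to V$. Then $\BB(\varphi,\varphi)=\C[\G^\varphi]$. The matrix coefficients of the $X(U)$, $U\in\Irr(\G)$, form a basis of $\BB(\varphi,\psi)$. We write $\BB(\varphi,\psi)_U$ for the span of the coefficients of $X(U)$.

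There is a faithful state $h$ on $\BB(\varphi,\psi)$ that vanishes on $\BB(\varphi,\psi)_U$ for every nontrivial irreducible $U$. Its GNS-representation gives algebras $C_r(\varphi,\psi)\subset L^\infty(\varphi,\psi)$, on which $h$ remains faithful. The spaces $\BB(\varphi,\psi)_U$, $U\in\Irr(\G)$, are mutually orthogonal. Hence, if $(b_k)_k$ is an orthonormal basis of one of them, then
$$
E_U(x)=\sum_kh(b_k^*x)b_k
$$
is a normal finite rank projection of $L^\infty(\varphi,\psi)$ onto $\BB(\varphi,\psi)_U$ that kills the other coefficient spaces. For a third functor $\psi'$ we have a $*$-homomorphism
$$
\Delta\colon\BB(\varphi,\psi)\to\BB(\varphi,\psi')\otimes\BB(\psi',\psi),\qquad X_{\varphi\psi}(U)\mapsto X_{\varphi\psi'}(U)_{12}X_{\psi'\psi}(U)_{13}.
$$
It satisfies $(h\otimes h)\Delta=h$, so it extends to an embedding of $C_r(\varphi,\psi)$ into the minimal tensor product $C_r(\varphi,\psi')\otimes C_r(\psi',\psi)$.

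Finally, let $U$ be irreducible. Choose orthonormal bases of $\varphi(U)$ and $\psi(U)$ diagonalizing the operators $\rho_U$ of $\G^\varphi$ and $\G^\psi$, with eigenvalues $\rho^\varphi_k$ and $\rho^\psi_l$, and write $X(U)=(x_{kl})_{k,l}$. In suitable orthonormal bases the unitary $X(\bar U)$ has entries $(\rho_k^\varphi/\rho_l^\psi)^{1/2}x_{kl}^*$. In particular,
\begin{equation}\label{eq:conj}
\sum_l\frac{\rho^\varphi_k}{\rho^\psi_l}\,x_{kl}^*x_{kl}=1\ \ \text{for all }k,\qquad
\sum_k\frac{\rho^\varphi_k}{\rho^\psi_l}\,x_{kl}x_{kl}^*=1\ \ \text{for all }l.
\end{equation}

The next lemma is a special case of the main result of~\cite{DLRZ02}. Note that it assumes nothing about $\G^\varphi$.

\begin{lem}\label{lem:link}
If $\G$ is coamenable, then $L^\infty(\omega,\varphi)$ and $L^\infty(\varphi,\omega)$ are injective for every unitary fiber functor $\varphi$.
\end{lem}

\begin{proof}
As $\varepsilon$ is a state on $C_r(\G)$, it is a weak$^*$ limit of states $\mu_k$ that are finite sums of functionals $h(a^*\cdot a)$ with $a\in\C[\G]$. Each $\mu_k$ vanishes on the coefficients of all but finitely many irreducible representations. Therefore the maps $(\mu_k\otimes\iota)\Delta$ on $C_r(\omega,\varphi)$ are unital, completely positive and of finite rank, and they converge to the identity pointwise in norm. It follows that $C_r(\omega,\varphi)$ is nuclear, so its weak closure is injective. For $C_r(\varphi,\omega)$ we use the maps $(\iota\otimes\mu_k)\Delta$.
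\end{proof}

\subsection{Function algebras of \texorpdfstring{$q$}{q}-deformations}

From now on $0<q<1$, and $G$ is a simply connected compact simple Lie group of type A, D or E. Let $T$ be a maximal torus. The simple roots $\alpha_j$ are viewed as characters of $T$, the coroots as homomorphisms $\alpha_j^\vee\colon\T\to T$, and the simple reflections are denoted by $s_j$. The quantum group $G_q$ is coamenable and contains $T$. We write $\pi_T\colon\C[G_q]\to C(T)$ for the restriction map and $U(t)$ for the action of $t\in T$ on $H_U$.

Define operators on $\ell^2(\Z_+)$ by
$$
Se_n=(1-q^{2n})^{1/2}e_{n-1},\qquad De_n=q^ne_n.
$$
The algebra $\C[\SU_q(2)]$ has a representation sending the fundamental matrix to
\begin{equation}\label{eq:SD}
\begin{pmatrix}S&-qD\\ D&S^*\end{pmatrix}.
\end{equation}
For the fundamental representation of $\SU_q(2)$ we have $\rho=\diag(q^{-1},q)$. Every simple root $\alpha_j$ determines a copy of $\SU_q(2)$ in $G_q$, and hence a representation $\pi_j$ of $\C[G_q]$ on $\ell^2(\Z_+)$. For an element $w$ of the Weyl group with a chosen reduced expression $w=s_{j_1}\cdots s_{j_k}$, put
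$$
\pi_w=(\pi_{j_1}\otimes\dots\otimes\pi_{j_k})\Delta^{(k-1)}\colon\C[G_q]\to B(\KK_w),\qquad\KK_w=\ell^2(\Z_+)^{\otimes k}.
$$

We will rely on the following known description of $L^\infty(G_q)$, see e.g.~\cite{Tom15}.

\begin{thm}[\cite{Soi91,RY01}]\label{thm:SRY}
For any reduced expression of the longest element $w_0$, the homomorphism $(\pi_{w_0}\otimes\pi_T)\Delta$ extends to an isomorphism
$$
L^\infty(G_q)\cong B(\KK_{w_0})\vt L^\infty(T).
$$
\end{thm}

Indeed, by Soibelman~\cite{Soi91} the C$^*$-algebra $C(G_q)$ is of type I, and the representations obtained by evaluating $(\pi_{w_0}\otimes\pi_T)\Delta$ at the points of $T$ are irreducible and pairwise inequivalent. So the image is weakly dense. By Reshetikhin and Yakimov~\cite{RY01}, the Haar state is the pull-back of a faithful normal state $\Tr(\Lambda\,\cdot)\otimes\int_Tdt$, where $\Lambda$ is a diagonal operator.

The next fact is also known, cf.~\cite[Lemma~3.4]{NT12} and \cite[Section~3.2]{NY15}.

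\begin{lem}\label{lem:torus}
For every $w$ there is a unitary representation $t\mapsto v_t$ of $T$ on $\KK_w$ such that
$$
(U(t)\otimes v_t^*)\,\pi_w(U)\,\big(U(w^{-1}(t))^*\otimes v_t\big)=\pi_w(U)
$$
for all $t\in T$ and $U\in\Rep(G_q)$.
\end{lem}

\begin{proof}
For $w=s_j$ put $v_te_n=\alpha_j(t)^{-n}e_n$. If $t\in\ker\alpha_j$, then $s_j(t)=t$ and $U(t)\otimes1$ commutes with $\pi_j(U)$, so the identity holds. If $t=\alpha_j^\vee(z)$, it is an identity for representations of $\SU_q(2)$. It suffices to check it on the matrix~\eqref{eq:SD}, where it reduces to $v_tSv_t^*=z^2S$ and $v_tDv_t^*=D$. These two subgroups generate $T$. For general $w$ we take the tensor product of the representations attached to $s_{j_1},\dots,s_{j_k}$, the $m$-th of them being composed with the automorphism $s_{j_{m-1}}\cdots s_{j_1}$ of $T$.
\end{proof}

\bigskip

\section{Twisting along a Levi subgroup}

\subsection{The Levi subgroup and its fiber functors}

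Fix a simple root $\alpha_i$, and put $Z=\ker\alpha_i\subset T$ and $z_0=\alpha_i^\vee(-1)\in Z$. The group $Z$ commutes with the copy of $\SU_q(2)$ attached to $\alpha_i$. Together they generate the closed quantum subgroup
$$
L=(\SU_q(2)\times Z)/\langle(-1,z_0)\rangle
$$
of $G_q$, which contains $T$. It is coamenable, being a quotient of $\SU_q(2)\times Z$. An irreducible representation of $L$ is given by a spin $n/2$ and a character of $Z$ that takes the value $(-1)^n$ at $z_0$.

Both $\pi_i$ and $\pi_T$ factor through $\C[L]$. Apply Theorem~\ref{thm:SRY} to $\SU_q(2)$, tensor with $L^\infty(Z)$, and take fixed points under translation by $(-1,z_0)$. We see that $(\pi_i\otimes\pi_T)\Delta$ extends to an isomorphism
\begin{equation}\label{eq:LinfL}
L^\infty(L)\cong B(\ell^2(\Z_+))\vt L^\infty(T).
\end{equation}
It turns the right translations by $T$ into the translations on $L^\infty(T)$.

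\begin{prop}\label{prop:functors}
Assume $G$ has rank at least $2$. For every integer $N$ with $2\le N\le q+q^{-1}$ there is a unitary fiber functor $\varphi_N$ on $\Rep(L)$ that maps every irreducible representation of spin $n/2$ to a space of dimension $N_n$, where
$$
N_0=1,\qquad N_1=N,\qquad N_{n+1}=NN_n-N_{n-1}.
$$
\end{prop}

\begin{proof}
Let $\Phi(a,b,c)=(-1)^{abc}$ be the nontrivial $3$-cocycle on $\Z/2\Z$. Multiplying the associativity morphisms of $\Rep(\SU_q(2))$ by $\Phi$, evaluated on twice the spins, gives a C$^*$-tensor category $\Rep(\SU_q(2))^\Phi$ that is equivalent to $\Rep(\SU_{-q}(2))$, see~\cite{NY15}. Following that paper, we trivialize $\Phi$ by lifting it to a lattice.

Take a simple root $\alpha_j$ adjacent to $\alpha_i$. The one-parameter subgroup $z\mapsto\alpha_i^\vee(z)\alpha_j^\vee(z^2)$ lies in $Z$ and takes the value $z_0$ at $z=-1$. It therefore acts on an irreducible representation $V$ of $L$ of spin $n/2$ by $z\mapsto z^{\deg V}$, where $\deg V\equiv n\pmod2$. This defines a $\Z$-grading of $\Rep(L)$. The cochain $f(a,b)=(-1)^{\lfloor a/2\rfloor b}$ on $\Z$ satisfies
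$$
f(b,c)f(a+b,c)^{-1}f(a,b+c)f(a,b)^{-1}=(-1)^{abc}.
$$
Hence the restriction functor, equipped with the tensor structure given on $V\otimes V'$ by the scalar $f(\deg V,\deg V')$, is a unitary tensor functor $\Rep(L)\to\Rep(\SU_q(2))^\Phi$.

By \cite[Section~5]{BDV06}, every matrix $F\in M_N(\C)$ with $F\bar F=1$ and $\Tr(F^*F)=q+q^{-1}$ defines a unitary fiber functor on $\Rep(\SU_{-q}(2))$ mapping the fundamental representation to $\C^N$. We can take
$$
F=\begin{pmatrix}0&x\\x^{-1}&0\end{pmatrix}\oplus1_{N-2},\qquad x>0,\quad x^2+x^{-2}=q+q^{-1}-N+2.
$$
Let $\varphi_N$ be the composition of the two functors. The formula for the dimensions follows from the fusion rules of $\SU(2)$.
\end{proof}

\subsection{The twisted quantum groups}

A unitary fiber functor $\varphi$ on $\Rep(L)$ can be composed with the restriction functor $\Rep(G_q)\to\Rep(L)$. We denote the composition again by $\varphi$.

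\begin{defn}
The \emph{twist of $G_q$ along $L$} by $\varphi$ is the compact quantum group $G_q^\varphi$ defined by the fiber functor $\varphi$ on $\Rep(G_q)$.
\end{defn}

We write $U^\varphi\in B(\varphi(U))\otimes\C[G_q^\varphi]$ for the representation corresponding to $U\in\Rep(G_q)$. The next result is an instance of Banica's Kesten type criterion~\cite{Ban99}.

\begin{prop}\label{prop:noncoam}
If $\varphi=\varphi_N$ with $N\ge3$, then neither $G_q^\varphi$ nor $L^\varphi$ is coamenable.
\end{prop}

\begin{proof}
We have $N_n>n+1$ for $n\ge1$. Take a self-conjugate representation $U$ of $G_q$ on which the subgroup $\SU_q(2)\subset L$ acts nontrivially. Then $\dim\varphi(U)>\dim H_U$. The character $\chi$ of $U^\varphi$ is self-adjoint, and
$$
h(\chi^{2k})=\dim\Hom_{G_q}(\mathbf 1,U^{\otimes2k})\le(\dim H_U)^{2k}.
$$
Since $h$ is faithful on $C_r(G_q^\varphi)$, the norm of $\chi$ in this algebra is at most $\dim H_U$. But $\varepsilon(\chi)=\dim\varphi(U)$, so the counit is unbounded. The proof for $L^\varphi$ is the same.
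\end{proof}

\bigskip

\section{Function algebras of the twists}
\label{sec:function}

Throughout this section we assume that
\begin{equation}\label{eq:w0}
w_0\alpha_i\ne-\alpha_i.
\end{equation}
Such a simple root exists exactly when $w_0\ne-1$, that is, in types $\mathrm A_n$ ($n\ge2$), $\mathrm D_{2n+1}$ and $\mathrm E_6$. The algebras $\BB(\varphi,\psi)$, $C_r(\varphi,\psi)$, $L^\infty(\varphi,\psi)$ and the unitaries $X_{\varphi\psi}$ will always be those of $L$.

\subsection{A factorization of the representations}

Define $i^*$ by $w_0\alpha_i=-\alpha_{i^*}$, and put $w=s_iw_0s_i=w_0s_{i^*}s_i$. Since $i^*\ne i$, we have $\ell(w)=\ell(w_0)-2$. Consequently, any reduced expression of $w$ extends to a reduced expression
\begin{equation}\label{eq:reduced}
w_0=s_iws_i.
\end{equation}
This is the only consequence of~\eqref{eq:w0} that we use. We fix such an expression and write $\KK=\KK_w$.

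For a unitary fiber functor $\varphi$ on $\Rep(L)$, consider the von Neumann algebra
$$
\NN^\varphi=L^\infty(\varphi,\omega)\vt B(\KK)\vt L^\infty(\omega,\varphi).
$$
The torus acts on the outer factors by the $h$-preserving automorphisms $\varrho_t$ and $\lambda_t$ given by
$$
\varrho_t\big(X_{\varphi\omega}(V)\big)=X_{\varphi\omega}(V)(V(t)\otimes1),\qquad
\lambda_t\big(X_{\omega\varphi}(V)\big)=(V(t)\otimes1)X_{\omega\varphi}(V).
$$
With $v_t$ as in Lemma~\ref{lem:torus}, we get a continuous action
$$
\gamma_t=\varrho_t\otimes\Ad v_t^*\otimes\lambda_{w^{-1}(t)}^{-1}
$$
of $T$ on $\NN^\varphi$. Its fixed point algebra is denoted by $(\NN^\varphi)^T$.

\begin{lem}\label{lem:Theta}
There is a unital $*$-homomorphism $\Theta^\varphi\colon\C[G_q^\varphi]\to(\NN^\varphi)^T$ such that
\begin{equation}\label{eq:Theta}
\Theta^\varphi(U^\varphi)=X_{\varphi\omega}(U|_L)_{12}\,\pi_w(U)_{13}\,X_{\omega\varphi}(U|_L)_{14}
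\end{equation}
for all $U\in\Rep(G_q)$.
\end{lem}

\begin{proof}
Each of the three factors in~\eqref{eq:Theta} is unitary and satisfies~\eqref{eq:link} for the appropriate pair of fiber functors on $\Rep(G_q)$. Their coefficients lie in commuting algebras, so the product satisfies~\eqref{eq:link} as well. By universality we get a homomorphism into $\NN^\varphi$. Applying $\gamma_t$ to~\eqref{eq:Theta} amounts to replacing $\pi_w(U)$ by the left hand side of the identity in Lemma~\ref{lem:torus}. Hence the image is fixed by $\gamma$.
\end{proof}

We first consider $\varphi=\omega$. In this case $G_q^\omega=G_q$, both outer factors of $\NN^\omega$ are equal to $L^\infty(L)$, and $\varrho$ and $\lambda$ are the right and left translations.

\begin{prop}\label{prop:untwisted}
The homomorphism $\Theta^\omega$ extends to an isomorphism $L^\infty(G_q)\cong(\NN^\omega)^T$.
\end{prop}

\begin{proof}
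Applying~\eqref{eq:LinfL} to the first factor, we identify $\NN^\omega$ with $L^\infty(T;M)$, where
$$
M=B(\ell^2(\Z_+))\vt B(\KK)\vt L^\infty(L).
$$
The action becomes $(\gamma_tx)(t')=\gamma'_t(x(t't))$, with $\gamma'_t=\iota\otimes\Ad v_t^*\otimes\lambda^{-1}_{w^{-1}(t)}$. The automorphism of $L^\infty(T;M)$ sending $x$ to the function $t\mapsto\gamma'_t(x(t))$ conjugates $\gamma$ to the action by translations. Thus the fixed points of $\gamma$ are the weakly continuous functions $t\mapsto(\gamma'_t)^{-1}(m)$, $m\in M$, and evaluation at the identity of $T$ is an isomorphism $(\NN^\omega)^T\cong M$.

For $a\in\C[G_q]$, the function $\Theta^\omega(a)$ is continuous. If we apply~\eqref{eq:LinfL} also to the last factor of $M$, its value at the identity becomes
$$
(\pi_i\otimes\pi_w\otimes\pi_i\otimes\pi_T)\Delta^{(3)}(a)\in B\big(\ell^2(\Z_+)\otimes\KK\otimes\ell^2(\Z_+)\big)\vt L^\infty(T)=M.
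$$
By~\eqref{eq:reduced} this is $(\pi_{w_0}\otimes\pi_T)\Delta(a)$, so the claim follows from Theorem~\ref{thm:SRY}.
\end{proof}

\subsection{Fixed point description}

We now transfer Proposition~\ref{prop:untwisted} to an arbitrary $\varphi$. Conceptually this is an application of the correspondence between actions of monoidally equivalent quantum groups~\cite{DV10}, but we give a direct argument. It rests on the fact that the image of $\Theta^\varphi$ is described by multiplicity spaces that do not involve $\varphi$.

For $V,V'\in\Irr(L)$, put
$$
\PP_{V,V'}=B(H_{V'},H_V)\otimes B(\KK),
$$
and let $T$ act on this space by $x\mapsto(V(t)\otimes v_t^*)\,x\,(V'(w^{-1}(t))^*\otimes v_t)$. Denote by $\Sm_{V,V'}\subset\PP_{V,V'}$ the linear span of the elements
\begin{equation}\label{eq:S}
(r^*\otimes1)\pi_w(U)(r'\otimes1),
\end{equation}
where $U\in\Rep(G_q)$, $r\in\Hom_L(V,U|_L)$ and $r'\in\Hom_L(V',U|_L)$. By Lemma~\ref{lem:torus} it is contained in the space $\PP_{V,V'}^T$ of fixed points.

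Given $\varphi$, consider the subspace
$$
\NN^\varphi_{V,V'}=\BB(\varphi,\omega)_V\otimes B(\KK)\otimes\BB(\omega,\varphi)_{V'}\subset\NN^\varphi.
$$
Let $C^\varphi_{V,V'}$ be the linear dual of the finite dimensional space $B(\varphi(V'),\varphi(V))$, and define
$$
J^\varphi\colon C^\varphi_{V,V'}\otimes\PP_{V,V'}\to\NN^\varphi_{V,V'},\qquad
J^\varphi(\nu\otimes x)=(\nu\otimes\iota)\big(X_{\varphi\omega}(V)_{12}\,x_{13}\,X_{\omega\varphi}(V')_{14}\big).
$$
In coordinates, if $\nu$ picks out the $(k,l)$-entry and $x=e_{ab}\otimes x_0$, then
$$
J^\varphi(\nu\otimes x)=X_{\varphi\omega}(V)_{ka}\otimes x_0\otimes X_{\omega\varphi}(V')_{bl}.
$$
As the matrix coefficients are linearly independent, $J^\varphi$ is a linear isomorphism and a homeomorphism for the $\sigma$-weak topologies. It is $T$-equivariant, with $T$ acting trivially on $C^\varphi_{V,V'}$.

For $U$, $r$, $r'$ as in~\eqref{eq:S}, the first identity in~\eqref{eq:link} gives
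\begin{multline}\label{eq:compress}
(\varphi(r)^*\otimes1)\Theta^\varphi(U^\varphi)(\varphi(r')\otimes1)\\
=X_{\varphi\omega}(V)_{12}\big((r^*\otimes1)\pi_w(U)(r'\otimes1)\big)_{13}X_{\omega\varphi}(V')_{14}.
\end{multline}
The ranges of the operators $\varphi(r)$ span $\varphi(U)$ as $V$ and $r$ vary. We conclude that
\begin{equation}\label{eq:image}
\Theta^\varphi(\C[G_q^\varphi])=\bigoplus_{V,V'\in\Irr(L)}J^\varphi\big(C^\varphi_{V,V'}\otimes\Sm_{V,V'}\big).
\end{equation}

\begin{thm}\label{thm:fixed}
For every unitary fiber functor $\varphi$ on $\Rep(L)$, the homomorphism $\Theta^\varphi$ extends to an isomorphism
$$
L^\infty(G_q^\varphi)\cong\big(L^\infty(\varphi,\omega)\vt B(\KK)\vt L^\infty(\omega,\varphi)\big)^T.
$$
\end{thm}

\begin{proof}
It suffices to prove two statements: the image of $\Theta^\varphi$ is $\sigma$-weakly dense in $(\NN^\varphi)^T$, and the Haar state of $G_q^\varphi$ is the pull-back of a faithful normal state on $\NN^\varphi$.

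We start by showing that $\Sm_{V,V'}$ is $\sigma$-weakly dense in $\PP^T_{V,V'}$. Take $x\in\PP^T_{V,V'}$ and a nonzero $\nu\in C^\omega_{V,V'}$. Then $J^\omega(\nu\otimes x)\in(\NN^\omega)^T$, so by Proposition~\ref{prop:untwisted} this element is the $\sigma$-weak limit of a net in $\Theta^\omega(\C[G_q])$. Apply the normal map $E_V\otimes\iota\otimes E_{V'}$ to this net. The limit does not change, and by~\eqref{eq:image} the new net lies in $J^\omega(C^\omega_{V,V'}\otimes\Sm_{V,V'})$. Applying $(J^\omega)^{-1}$ and then a functional on $C^\omega_{V,V'}$ that equals $1$ on $\nu$, we obtain a net in $\Sm_{V,V'}$ converging to $x$.

Now use~\eqref{eq:image} for the functor $\varphi$. It shows that the $\sigma$-weak closure of the image of $\Theta^\varphi$ contains
$$
J^\varphi\big(C^\varphi_{V,V'}\otimes\PP^T_{V,V'}\big)=(\NN^\varphi_{V,V'})^T
$$
for all $V$ and $V'$. The spaces $\NN^\varphi_{V,V'}$ span a $\sigma$-weakly dense subspace of $\NN^\varphi$, and the normal conditional expectation $\int_T\gamma_t\,dt$ maps each of them onto its fixed points. This proves the first statement.

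\smallskip

Turning to the second statement, transport the Haar state of $G_q$ to $(\NN^\omega)^T$ using Proposition~\ref{prop:untwisted}, and compose it with $\int_T\gamma_t\,dt$. We get a faithful normal state on $\NN^\omega$. Let $\theta$ be its restriction to $1\otimes B(\KK)\otimes1$. We claim that the faithful normal state $h\otimes\theta\otimes h$ on $\NN^\varphi$ pulls back to the Haar state.

Let $U$ be a nontrivial irreducible representation of $G_q$. We have to check that $h\otimes\theta\otimes h$ annihilates the coefficients of~\eqref{eq:compress} for all $V$, $V'$, $r$, $r'$. This is clear if $V$ or $V'$ is nontrivial, since $h$ then vanishes on the corresponding outer factor. If both are trivial, \eqref{eq:compress} equals $1\otimes x\otimes1$ with $x=(r^*\otimes1)\pi_w(U)(r'\otimes1)\in B(\KK)$. The same formula for the functor $\omega$ says that in $\NN^\omega$ we have
$$
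1\otimes x\otimes1=\Theta^\omega\big((r^*\otimes1)U(r'\otimes1)\big).
$$
Therefore $\theta(x)$ is the value of the Haar state of $G_q$ on a matrix coefficient of $U$, which is zero.
\end{proof}

\begin{cor}\label{cor:inj}
The von Neumann algebra $L^\infty(G_q^\varphi)$ is injective for every unitary fiber functor $\varphi$ on $\Rep(L)$.
\end{cor}

\begin{proof}
Since $L$ is coamenable, Lemma~\ref{lem:link} shows that $\NN^\varphi$ is a tensor product of three injective von Neumann algebras. The algebra $(\NN^\varphi)^T$ is the range of a conditional expectation on $\NN^\varphi$, so it is injective too.
\end{proof}

Combining this with Propositions~\ref{prop:functors} and~\ref{prop:noncoam}, we get our main result.

\begin{thm}\label{thm:main}
Let $G$ be a simply connected compact simple Lie group with $w_0\ne-1$, and let $\alpha_i$ satisfy~\eqref{eq:w0}. Let $0<q<1$, and let $N$ be an integer with $3\le N\le q+q^{-1}$. Then the compact quantum group $\G=G_q^{\varphi_N}$ is not coamenable, but $L^\infty(\G)$ is injective. In other words, $\hat\G$ is a nonamenable discrete quantum group with an injective von Neumann algebra.
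\end{thm}

\begin{remk}
Corollary~\ref{cor:inj} is false without assumption~\eqref{eq:w0}. For $G=\SU(2)$ we have $L=G_q$. If $q+q^{-1}$ is an even integer $N\ge4$, then by~\cite{BDV06} one of the twists is a free orthogonal quantum group of Kac type with an $N$-dimensional fundamental representation. Its von Neumann algebra is not injective by Ruan's theorem.
\end{remk}

\subsection{The reduced C\texorpdfstring{$^*$}{*}-algebra}

Unlike the von Neumann algebra, the reduced C$^*$-algebra retains the quantum subgroup $L^\varphi$.

\begin{prop}\label{prop:nonnuclear}
The restriction map $\C[G_q^\varphi]\to\C[L^\varphi]$ extends to a surjective homomorphism $C_r(G_q^\varphi)\to C_r(L^\varphi)$. If $\varphi=\varphi_N$ and $N=q+q^{-1}\ge3$, then $L^\infty(L^\varphi)$ is not injective and $C_r(G_q^\varphi)$ is not nuclear.
\end{prop}

\begin{proof}
Let $A\subset B(\KK)$ be the norm closure of $\pi_w(\C[G_q])$. By Theorem~\ref{thm:fixed}, $\Theta^\varphi$ embeds $C_r(G_q^\varphi)$ into $C_r(\varphi,\omega)\otimes A\otimes C_r(\omega,\varphi)$. The operators $S$ and $D$ generate the Toeplitz algebra, which has a character with $S\mapsto1$ and $D\mapsto0$. A tensor power of this character gives a character of $A$ whose composition with $\pi_w$ is the counit. Applying it to the middle factor, we obtain a homomorphism
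$$
C_r(G_q^\varphi)\to C_r(\varphi,\omega)\otimes C_r(\omega,\varphi),\qquad U^\varphi\mapsto X_{\varphi\omega}(U|_L)_{12}X_{\omega\varphi}(U|_L)_{13}.
$$
This is the restriction map followed by the embedding $\Delta$ of $C_r(L^\varphi)=C_r(\varphi,\varphi)$ from Section~\ref{sec:linking}, which proves the first statement.

If $N=q+q^{-1}$, then $N_n$ is the quantum dimension of the representations of spin $n/2$, so $L^\varphi$ is of Kac type. By Proposition~\ref{prop:noncoam} and Ruan's theorem, $L^\infty(L^\varphi)$ is not injective. Hence $C_r(L^\varphi)$ is not nuclear. As nuclearity passes to quotients, neither is $C_r(G_q^\varphi)$.
\end{proof}

Thus injectivity of $L^\infty(\G)$ does not imply nuclearity of $C_r(\G)$, and it is not inherited by closed quantum subgroups.

\bigskip

\section{Twisted \texorpdfstring{$\SU_q(3)$}{SUq(3)}}

In this section $G=\SU(3)$ and $i=1$, so that $w_0=s_1s_2s_1$ and $w=s_2$. We fix an integer $N\ge3$, define $0<q<1$ by $q+q^{-1}=N$, and put $\varphi=\varphi_N$ and $\G=\SU_q(3)^\varphi$.

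\subsection{Generators and relations}

Let $U$ be the natural representation of $\SU_q(3)$ on $\C^3$. Its restriction to $L$ is the sum of a representation $V$ of spin $1/2$, on the first two coordinates, and a character. Accordingly $\varphi(U)=\C^N\oplus\C$, and we write
$$
U^\varphi=\begin{pmatrix}a&b\\c&d\end{pmatrix},
$$
where $a=(a_{jk})$ is an $N\times N$ matrix, $b=(b_j)$ is a column, $c=(c_j)$ is a row, and $d\in\C[\G]$. Put $y=cc^*=\sum_jc_jc_j^*$.

\begin{lem}\label{lem:relations}
The element $y$ commutes with all $b_j$ and $c_j$, its powers are linearly independent, and
\begin{gather}
\sum_jb_j^*b_j=q^2y,\qquad\sum_jb_jb_j^*=q^3y,\qquad\sum_jc_j^*c_j=q^{-1}y,\label{eq:rel1}\\
yd=q^2dy,\qquad d^kd^{*k}=\prod_{m=0}^{k-1}(1-q^{-2m}y)\quad(k\ge1).\label{eq:rel2}
\end{gather}
\end{lem}

\begin{proof}
By Theorem~\ref{thm:fixed} the homomorphism $\Theta^\varphi$ is injective, so we may compute in $\NN^\varphi$. Formula~\eqref{eq:Theta} reads
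$$
\Theta^\varphi(U^\varphi)=\begin{pmatrix}X'&0\\0&z'\end{pmatrix}_{12}
\begin{pmatrix}1&0&0\\0&S&-qD\\0&D&S^*\end{pmatrix}_{13}
\begin{pmatrix}X&0\\0&z\end{pmatrix}_{14}.
$$
Here $X'=X_{\varphi\omega}(V)=(x'_{jk})$ is a unitary $N\times2$ matrix, $X=X_{\omega\varphi}(V)=(x_{kj})$ is a unitary $2\times N$ matrix, and $z$, $z'$ are unitaries. Omitting $\Theta^\varphi$, we get
$$
b_j=-q\,x'_{j2}\otimes D\otimes z,\qquad c_j=z'\otimes D\otimes x_{2j},\qquad d=z'\otimes S^*\otimes z.
$$
Unitarity of $X$ and $X'$ gives $\sum_jx_{2j}x_{2j}^*=1$ and $\sum_j(x'_{j2})^*x'_{j2}=1$. In particular, $y=1\otimes D^2\otimes1$. The operator $\rho_V$ equals $\diag(q^{-1},q)$ on $H_V$. On $\varphi(V)$ it is the identity, because $\dim\varphi(V)=\dim_qV$. Hence~\eqref{eq:conj} gives
$$
\sum_jx_{2j}^*x_{2j}=q^{-1},\qquad\sum_jx'_{j2}(x'_{j2})^*=q.
$$
All the assertions now follow from the definitions of $S$ and $D$.
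\end{proof}

\subsection{Failure of the Haagerup property}

Let $\mu$ be a state on $\C[\G]$, with GNS-space $\HH$ and cyclic unit vector $\xi$. The algebra $\C[\G]$ acts on $\HH$ by bounded operators, and we suppress the representation in the notation. Let $p\in B(\HH)$ be the support projection of $y$. The next inequality says that if $\mu$ is close to the counit, then $\xi$ is close to $\ker y$.

\begin{prop}\label{prop:gap}
We have
$$
(N-2)\|p\xi\|^2\le2\Big(N-\re\sum_{j=1}^N\mu(a_{jj})\Big).
$$
\end{prop}

\begin{proof}
Consider $a$ as a contraction on $\HH^N$, and $b$ and $c^*$ as operators $\HH\to\HH^N$. Let $P$ and $Q$ be the projections onto the closures of the ranges of $c^*$ and $b$, respectively. They are the strong limits
$$
P=\lim_{\delta\downarrow0}c^*(y+\delta)^{-1}c,\qquad Q=\lim_{\delta\downarrow0}b(q^2y+\delta)^{-1}b^*.
$$
Since $y$ commutes with $b_j$ and $c_j$, relations~\eqref{eq:rel1} give
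\begin{equation}\label{eq:traces}
\sum_jP_{jj}=q^{-1}p,\qquad\sum_jQ_{jj}=qp.
\end{equation}
On the other hand, unitarity of $U^\varphi$ gives $ac^*=-bd^*$ and $a^*b=-c^*d$. So $aP=QaP$ and $a^*Q=Pa^*Q$, and therefore $Pa^*=a^*Q$.

Define $\Xi\colon\C^N\to\HH^N=\C^N\otimes\HH$ by $\Xi e_j=e_j\otimes\xi$, and let $\|\cdot\|_2$ denote the Hilbert--Schmidt norm. By~\eqref{eq:traces}, we have $\|P\Xi\|_2=q^{-1/2}\|p\xi\|$ and $\|Q\Xi\|_2=q^{1/2}\|p\xi\|$. Moreover,
$$
\|P\Xi\|_2\le\|Pa^*\Xi\|_2+\|(a^*-1)\Xi\|_2\le\|Q\Xi\|_2+\|(a^*-1)\Xi\|_2.
$$
Thus $(q^{-1/2}-q^{1/2})\|p\xi\|\le\|(a^*-1)\Xi\|_2$. It remains to note that $(q^{-1/2}-q^{1/2})^2=N-2$ and that, as $a$ is a contraction,
$$
\|(a^*-1)\Xi\|_2^2\le2N-2\re\sum_j\mu(a_{jj}).\qedhere
$$
\end{proof}

\begin{thm}\label{thm:haagerup}
The von Neumann algebra $L^\infty(\G)$ is injective, but $\hat\G$ does not have the Haagerup property. More precisely, if a state $\mu$ on $\C[\G]$ satisfies
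$$
\re\sum_{j=1}^N\mu(a_{jj})>N-\frac{N-2}{4},
$$
then the function $R\mapsto\|\mu(R)\|$ on $\Irr(\G)$ does not vanish at infinity.
\end{thm}

\begin{proof}
Injectivity is a special case of Corollary~\ref{cor:inj}. Since $\sum_j\varepsilon(a_{jj})=N$, the last statement implies that $\hat\G$ does not have the Haagerup property. So let $\mu$ be as in that statement. By Proposition~\ref{prop:gap} we have $\|p\xi\|^2<1/2$.

Let $\bar U^\varphi$ be the matrix obtained from $U^\varphi$ by replacing every entry with its adjoint. It is a representation of $\G$, not necessarily unitary. Denote by $e$ the last basis vector of $\C^{N+1}$, and take $\eta\in\ker y\subset\HH$. By~\eqref{eq:rel1} we have $b_j\eta=b_j^*\eta=0$, so
$$
U^\varphi(e\otimes\eta)=e\otimes d\eta,\qquad\bar U^\varphi(e\otimes\eta)=e\otimes d^*\eta.
$$
By~\eqref{eq:rel2}, the space $\ker y$ is invariant under $d$ and $d^*$, and $d^kd^{*k}$ acts on it as the identity. Therefore the representation $R_k=(U^\varphi)^{\otimes k}\otimes(\bar U^\varphi)^{\otimes k}$ satisfies
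\begin{equation}\label{eq:fixedvector}
R_k(e^{\otimes2k}\otimes\eta)=e^{\otimes2k}\otimes\eta\qquad\text{for all }\eta\in\ker y.
\end{equation}

Let $I\subset\Irr(\G)$ be the set of $R$ for which there are $k\ge1$ and an intertwiner $r\colon R_k\to R$ with $re^{\otimes2k}\ne0$. The element $d^kd^{*k}$ is the diagonal matrix coefficient of $R_k$ at $e^{\otimes2k}$. Decomposing $R_k$ into irreducibles, we see that it lies in the span of the coefficients of the representations in $I$. By Lemma~\ref{lem:relations} the elements $d^kd^{*k}$ are linearly independent, so $I$ is infinite.

Take $R\in I$, and let $v\in H_R$ be the unit vector obtained by normalizing a nonzero vector $re^{\otimes2k}$. By~\eqref{eq:fixedvector}, the unitary $R$ fixes $v\otimes(1-p)\xi$, and then so does $R^*$. Hence
$$
(\mu(R)v,v)=(R(v\otimes\xi),v\otimes\xi)=\|(1-p)\xi\|^2+(R(v\otimes p\xi),v\otimes p\xi).
$$
It follows that $\|\mu(R)\|\ge1-2\|p\xi\|^2>0$ for all $R$ in the infinite set $I$.
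\end{proof}

\begin{remk}
Injective von Neumann algebras have the Haagerup approximation property of~\cite{CS15,OT15}. So this property of $L^\infty(\G)$ does not imply the Haagerup property of $\hat\G$. Furthermore, $\G$ is monoidally equivalent to $\SU_q(3)$, whose dual is amenable. Hence the Haagerup property of discrete quantum groups is not invariant under monoidal equivalence.
\end{remk}

\bigskip

\end{document}
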